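\documentclass[a4paper,11pt]{amsproc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\dn}{\partial_{\perp}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Linking Numbers of Modular Knots and Central Values of $L$-Functions}
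\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghys asked for an arithmetic description of the linking number of two modular knots. We show that it is a sum over the whole automorphic spectrum, to which each form contributes a product of its periods along the two knots divided by its Casimir eigenvalue. The formula holds for every cofinite Fuchsian group, and it covers self-linking numbers, geometric intersection numbers, and the hyperbolic Rademacher symbol.

For the knots of a real quadratic field, it becomes an exact identity between linking numbers and central values of Rankin--Selberg $L$-functions. We deduce an asymptotic formula with a power saving for the linking numbers of cosets in class groups. We also show that the Ramanujan--Petersson conjecture for Maass forms of level one is equivalent to an inequality for self-linking numbers.
\end{abstract}

\maketitle
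\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Eisenstein series $E_4$ and $E_6$ identify $\PSL_2(\Z)\backslash\PSL_2(\R)$ with the complement of a trefoil in $S^3$. A primitive hyperbolic element $\gamma\in\PSL_2(\Z)$ determines a closed orbit $C_\gamma$ of the geodesic flow on this space, called a \emph{modular knot}. Ghys~\cite{Ghy} proved that its linking number with the trefoil is the Rademacher symbol $\Psi(\gamma)$.

This ties linking numbers to $L$-values. Let $D>1$ be a fundamental discriminant and $\Cl_D^+$ the narrow class group of $\Q(\sqrt D)$. Each class $A$ gives a modular knot $C_A$. If $\chi$ is a character of $\Cl_D^+$ taking the value $-1$ on the class $J$ of $(\sqrt D)$, then the classical formula of Hecke and Meyer (see~\cite{Zag}) reads
\begin{equation}\label{meyer}
\sum_{A\in\Cl_D^+}\chi(A)\Lk(C_A,\text{trefoil})=\pm\frac{2\sqrt D\,L(1,\chi)}{\zeta(2)}.
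\end{equation}

Ghys went on to ask for an arithmetic or combinatorial description of $\Lk(C_\gamma,C_\sigma)$. Duke--Imamo\={g}lu--T\'oth~\cite{DIT17} treated the symmetrized number
\[
\Psi_\gamma(\sigma)=\Lk(C_\gamma+C_{\gamma^{-1}},\,C_\sigma+C_{\sigma^{-1}})
\]
by means of a modular cocycle. Matsusaka~\cite{Mat24} related this hyperbolic Rademacher symbol to a hyperbolic Eisenstein series and computed it from continued fractions. For individual knots, Simon~\cite{Sim} found combinatorial formulas and a limit formula on the character variety. Recently Matsusaka~\cite{Mat26} obtained $\Lk(C_\gamma,C_\sigma)$ as a homogenized cycle integral along $\sigma$ of a modular integral attached to $\gamma$.

These modular integrals are built from one of the two knots, and they are not automorphic forms. Our aim is to express the linking number through automorphic forms that are independent of the knots, and so to find the counterpart of \eqref{meyer} for pairs.

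Let $u$ run through the spectrum of $\PSL_2(\Z)$. It consists of the Maass cusp forms and Eisenstein series, with Laplace eigenvalue $\lambda_u\ge 1/4$, and of the holomorphic cusp forms of all weights $2k$, with $\lambda_u=k(1-k)$. In Definition~\ref{defB} we attach to $u$ a number $B_u(C,C')$, made of products of periods of $u$ along $C$ and $C'$ and explicit gamma factors. We write $\ell$ for the length, and we frame each knot by the flow (Definition~\ref{defLk}).

\begin{thm}[Theorem~\ref{spectral}]\label{main1}
For any two modular knots $C$ and $C'$, equal or not,
\[
\Lk(C,C')=-\frac{3}{2\pi^2}\,\ell(C)\ell(C')-\frac1{2\pi}\lim_{T\to\infty}\int_{0<|\lambda_u|\le T}\frac{B_u(C,C')}{\lambda_u}\,du,
\]
where $du$ is the spectral measure.
\end{thm}

We prove this for null-homologous combinations of closed geodesics on any hyperbolic $2$-orbifold of finite area, compact or not. A special case diagonalizes the geometric intersection number (Corollary~\ref{inter}). When $C=C'$, Maass forms and holomorphic forms contribute with opposite signs. Each part diverges logarithmically, so the symmetric cutoff is essential.

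The gamma factors in $B_u$ are exactly those that cancel the archimedean factor in Waldspurger's formula. Let $\eta_D$ be the Kronecker character and $\theta_\chi$ the theta series of $\chi$. All $L$-functions below are taken without gamma factors and have centre $1/2$.

\begin{thm}\label{main2}
For every character $\chi$ of $\Cl_D^+$, we have
\begin{align*}
-\sum_{A,A'\in\Cl_D^+}\chi(A)\overline{\chi(A')}\Lk(C_A,C_{A'})
={}&\delta_\chi\frac{D\,L(1,\eta_D)^2}{\zeta(2)}
+\sqrt D\lim_{T\to\infty}\sum_{|\lambda_u|\le T}\frac{L(\frac12,u\times\theta_\chi)}{\lambda_u\,L(1,\Ad u)}\\
&+\frac{\sqrt D}{2\pi}\int_{\R}\frac{|L(\frac12+ir,\chi)|^2}{|\zeta(1+2ir)|^2}\frac{dr}{\frac14+r^2}.
\end{align*}
Here $u$ runs over all cuspidal Hecke eigenforms of level one, both Maass and holomorphic, and $\delta_\chi$ is $1$ for trivial $\chi$ and $0$ otherwise.
\end{thm}

The left-hand side is a cyclotomic integer of topological origin. The identity can be viewed as a real quadratic relative of the formulas of Gross--Zagier~\cite{GZ} and Gross~\cite{Gro}, with the linking pairing in place of the height pairing and the whole spectrum in place of a single weight.

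We give two applications. For $H\subset\Cl_D^+$ put $C_H=\sum_{A\in H}C_A$.

\begin{thm}\label{main3}
There is an absolute constant $\delta>0$ such that, for all fundamental discriminants $D,D'>1$ and all cosets of subgroups $H\subset\Cl_D^+$ and $H'\subset\Cl_{D'}^+$,
\[
\Lk(C_H,C_{H'})=-\frac{3}{2\pi^2}\,\ell(C_H)\ell(C_{H'})+O\big((DD')^{1/2-\delta}\big).
\]
\end{thm}

By Siegel's theorem, this is an asymptotic formula as $DD'\to\infty$ whenever the product of the two indices is at most $(DD')^{\delta/2}$. It thus applies to individual knots when the class numbers are small. For the full class groups, the linking number reduces to a count of intersections. That case is due to Jung--Sardari~\cite{JS}, following conjectures of Rickards~\cite{Ric}.

For the second application, let $T_m$ be the $m$-th Hecke correspondence, and put
\[
\mathcal E_\gamma(m):=-\Lk(T_mC_\gamma,T_mC_\gamma)-\frac{3}{2\pi^2}\sigma_1(m)^2\ell(C_\gamma)^2 .
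\]

\begin{thm}[Theorem~\ref{hecke}]\label{main4}
For every $\gamma$ we have $\mathcal E_\gamma(m)\ge -O_{\gamma,\epsilon}(m^{1+\epsilon})$. The opposite inequality $\mathcal E_\gamma(m)\le O_{\gamma,\epsilon}(m^{1+\epsilon})$ holds for every $\gamma$ if and only if all Hecke--Maass cusp forms of level one satisfy the Ramanujan--Petersson conjecture.
\end{thm}

The first inequality comes from Deligne's theorem. The second is only a reformulation of the conjecture, and we obtain no new bound towards it.

Several earlier works are close to ours. Jung--Sardari~\cite{JS} expand a smoothed intersection kernel spectrally in order to estimate it. Boulanger~\cite{Bou} expands linking numbers on a closed Riemannian $3$-manifold in eigenforms of the Hodge Laplacian. Dang--Rivi\`ere~\cite{DR} obtain linking numbers of geodesics on closed surfaces as values of Poincar\'e series. Bruinier--Li--M\"oller~\cite{BLM} relate intersections of geodesics to Siegel Maass forms. As for our tools, Proposition~\ref{GB} is a two-curve version of the curvature formulas for Arnold's invariant $J^+$ due to Lanzat--Polyak~\cite{LP} and Friesen~\cite{Fri}. The relation between winding functions and periods of normal derivatives appears in~\cite{DIT16}, and the recurrence \eqref{rec} is familiar from Guillemin--Kazhdan~\cite{GK} and Luo--Rudnick--Sarnak~\cite{LRS}. The new point is that this recurrence, divided by the Casimir eigenvalue, telescopes to the linking number as the weight tends to infinity.

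In Section~\ref{s2} we express linking numbers through crossing angles. Section~\ref{s3} proves the spectral formula, first in finite weight and then in the limit. Section~\ref{s4} proves Theorem~\ref{main2}, and Section~\ref{s5} contains the applications. Two auxiliary facts are placed in Appendices~\ref{appA} and~\ref{appB}.

\section{Linking numbers and crossing angles}\label{s2}

\subsection{Definitions}

In this section and the next, $\Gamma\subset\PSL_2(\R)$ is any cofinite Fuchsian group. Put $X=\Gamma\backslash\bbH$ and $M=\Gamma\backslash\PSL_2(\R)$. Let $V$ be the area of $X$ for $d\mu=y^{-2}dx\,dy$. We identify $\PSL_2(\R)$ with the unit tangent bundle of $\bbH$, and write $(z,\varphi)$ for the vector $ye^{i\varphi}$ at $z$. The geodesic flow is right multiplication by $a_t=\diag(e^{t/2},e^{-t/2})$. The connection form
\[
\omega=d\varphi+\frac{dx}{y}
\]
descends to $M$, vanishes along the flow, and satisfies $d\omega=d\mu$. We orient $M$ by $d\mu\wedge\omega$.

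Near a cusp, scaled to $i\infty$ with width $1$, the pair $(q,\varphi)$ with $q=e^{2\pi iz}$ is a coordinate system on $M$. Adding the circle $q=0$ at each cusp gives a closed manifold $\overline M$, Seifert fibred over the compactification $\overline X$. Its Euler number $\pm V/2\pi$ is non-zero, so $H_1(\overline M,\R)=H_1(\overline X,\R)$. For $\Gamma=\PSL_2(\Z)$, the map
\[
(z,\varphi)\mapsto\big(E_4(z)e^{2i\varphi},E_6(z)e^{3i\varphi}\big),
\]
taken modulo positive scalars acting with weights $(2,3)$, is the usual embedding in $S^3$. It extends to $q=0$ and identifies $\overline M$ with $S^3$.

\begin{defi}\label{defLk}
A \emph{geodesic cycle} is a finite real combination $C=\sum m_\gamma C_\gamma$ of primitive closed orbits whose projection $c$ vanishes in $H_1(\overline X,\R)$. We put $\ell(C)=\sum m_\gamma\ell(C_\gamma)$. For two geodesic cycles, $\Lk(C,C')$ is the linking number in $\overline M$ of $C$ and $C'g$, where $g\in\PSL_2(\R)$ is close to $1$ and not diagonal.
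\end{defi}

The diagonal group has codimension two, so the choice of $g$ does not matter. The pairing $\Lk$ is symmetric and bilinear, and it is the usual linking number for disjoint cycles. If $\overline X$ has genus zero, every closed orbit is a geodesic cycle.

Let $S_\gamma\subset\bbH$ be the oriented axis of $\gamma$. The \emph{winding function} $w$ of $C$ is the $\Gamma$-invariant function that is locally constant off the translates of the axes, increases by $m_\gamma$ on crossing a translate of $S_\gamma$ from right to left, and satisfies $\int_Xw\,d\mu=0$. It exists because $c$ is null-homologous. It is bounded, and constant near each cusp.

A \emph{crossing} of $C_\gamma$ and $C_\sigma$ is a double coset $p=\langle\gamma\rangle g\langle\sigma\rangle$ such that $gS_\sigma$ meets $S_\gamma$ transversally. We denote by $\theta_p\in(0,\pi)$ the angle between the oriented tangents. For cycles $C$ and $C'$, the symbol $\sum_p$ means the finite sum over the crossings of all pairs of components, each weighted by $m_\gamma m'_\sigma$.

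\subsection{A Gauss--Bonnet formula}

\begin{prop}\label{GB}
For geodesic cycles $C,C'$ with winding functions $w,w'$, we have
\[
-2\pi\Lk(C,C')=\sum_p(\pi-\theta_p)+\int_Xww'\,d\mu .
\]
\end{prop}

\begin{proof}
Move every vector of $C'$ a small distance $\delta$ to its left by parallel transport. This gives a cycle $C''=C'g$ as in Definition~\ref{defLk}. Its projection $c''$ consists of curves equidistant from the components of $c'$. It is transverse to $c$, and its crossings with $c$ are small displacements of those of $c'$. Let $w''$ be its winding function. At a crossing $p$, let $\varepsilon_p=\pm1$ be the orientation of the pair of tangents to $c$ and $c''$, and let $\vartheta_p\in(0,2\pi)$ be the counterclockwise angle from the first to the second. Then $\varepsilon_p(\pi-\vartheta_p)\to\pi-\theta_p$ as $\delta\to0$.

Let $C^\vartheta$ be the image of $C$ under $\varphi\mapsto\varphi+\vartheta$, and let $\mathcal L(\vartheta)$ be the linking number of $C^\vartheta$ and $C''$. We compute the integral of $\mathcal L$ in two ways.

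As $\vartheta$ passes $\vartheta_p$, a strand of $C^\vartheta$ moves from below to above a strand of $C''$ in the positively oriented coordinates $(x,y,\varphi)$. So $\mathcal L$ is a step function that jumps by $\varepsilon_p$ (times the weight of $p$) at $\vartheta_p$. Periodicity gives $\sum_p\varepsilon_p=0$, and hence
\begin{equation}\label{way1}
\int_0^{2\pi}\mathcal L(\vartheta)\,d\vartheta=2\pi\Lk(C,C')+\sum_p\varepsilon_p(\pi-\vartheta_p).
\end{equation}

Next choose cusp neighbourhoods disjoint from $c$ and $c''$. In them, multiply the term $dx/y$ of $\omega$ by a cutoff function of $y$ that vanishes for large $y$. This gives a smooth form $\tilde\omega$ on $\overline M$. The form $d\tilde\omega$ comes from $\overline X$, and it has the same integral as $d\mu$ over each cusp neighbourhood.

Let $\Sigma$ be a smooth real $2$-chain with boundary $C''$, transverse to the immersed tori swept out by the $C^\vartheta$. For almost all $\vartheta$, the value $\mathcal L(\vartheta)$ is the intersection number $C^\vartheta\cdot\Sigma$. On these tori $\tilde\omega=d\vartheta$, and they carry the jumps of $w$. Therefore, by Stokes' theorem on the pieces into which they cut $\Sigma$,
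\begin{equation}\label{way2}
\int_0^{2\pi}\mathcal L(\vartheta)\,d\vartheta=\int_\Sigma dw\wedge\tilde\omega=\int_{C''}w\,\omega-\int_\Sigma w\,d\tilde\omega .
\end{equation}
To check the first sign, let $c$ run in the positive $x$-direction. Then $w$ increases with $y$, and a surface oriented by $dy\wedge d\varphi$ meets $C^\vartheta$ positively.

The local degree of $\Sigma\to\overline X$ is $w''$ plus a constant. Since $w$ has mean zero, and both functions are constant on the cusp neighbourhoods, the last integral in \eqref{way2} equals $\int_Xww''\,d\mu$. As $\delta\to0$ it tends to $\int_Xww'\,d\mu$. Also $\int_{C''}w\,\omega\to0$, because $\omega$ vanishes along $C'$. Comparing \eqref{way1} and \eqref{way2} finishes the proof.
\end{proof}

\begin{ex}\label{exsym}
The sum $C_\gamma+C_{\gamma^{-1}}$ is always a geodesic cycle, with $w=0$. A crossing of $C_\gamma$ and $C_\sigma$ with angle $\theta$ gives four crossings of the symmetrized cycles, with angles $\theta,\theta,\pi-\theta,\pi-\theta$. So the symmetrized linking number is $-I(\gamma,\sigma)$, where $I(\gamma,\sigma)$ is the number of crossings. This is Birkhoff's theorem in the form used in~\cite{DIT17}, and it shows that our orientation agrees with that of~\cite{DIT17,Mat24}.
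\end{ex}

\section{The spectral formula}\label{s3}

\subsection{Periods in weight $2n$}

Let $\mathcal H_n$ be the space of functions $F(z)e^{in\varphi}$ on $M$ with $\int_X|F|^2d\mu<\infty$. The raising and lowering operators
\[
R=e^{i\varphi}(2y\partial_z-\partial_\varphi),\qquad L=e^{-i\varphi}(2y\partial_{\bar z}-\partial_\varphi)
\]
satisfy $R^*=-L$, and $(R+L)/2$ generates the geodesic flow. The Casimir operator $\Omega=-y^2(\partial_x^2+\partial_y^2)+2y\partial_x\partial_\varphi$ acts on $\mathcal H_n$ as
\[
\Omega=-LR-n(n+1)=-RL-n(n-1).
\]
The \emph{spectrum} of $\Gamma$ consists of the following eigenfunctions $u$, with eigenvalues $\lambda_u=s(1-s)$.
\begin{itemize}
\item[(M)] An orthonormal basis of the non-constant square-integrable Laplace eigenfunctions on $X$, and the Eisenstein series $E_{\mathfrak a}(z,\frac12+ir)$ for all cusps $\mathfrak a$ and $r\in\R$. Here $\lambda_u>0$, and we put $k=0$.
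\item[(H)] The functions $f(z)y^ke^{ik\varphi}$, where $k\ge1$ and $f$ runs over an orthonormal basis of $S_{2k}(\Gamma)$. Here $s=k$.
\end{itemize}
The measure $du$ is counting measure on the discrete part, and $dr/4\pi$ on the Eisenstein series of each cusp. For each $u$ define $u_k=u$ and
\[
u_{n+1}=\big(\lambda_u+n(n+1)\big)^{-1/2}Ru_n\qquad(n\ge k).
\]
Then $Lu_{n+1}=-(\lambda_u+n(n+1))^{1/2}u_n$, and $Lu=0$ in case (H). For $n\ge0$, the functions $u_n$ with $k\le n$, together with the constant $V^{-1/2}$ if $n=0$, give the spectral resolution of $\Omega$ on $\mathcal H_n$ (see~\cite{Roe,Fay}). The non-zero eigenvalues do not accumulate at $0$.

For a geodesic cycle $C$, put $P_C(F)=\sum m_\gamma\int_{C_\gamma}F\,dt$. In case (M), let $\dn u=\frac i2(R-L)u$ be the derivative of $u$ along the unit normal pointing to the left.

\begin{defi}\label{defB}
In case (M), put
\[
\kappa_u=\frac{2\,\Gamma(\frac{1+s}2)\Gamma(1-\frac s2)}{\Gamma(\frac s2)\Gamma(\frac{1-s}2)}>0,
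\]
\[
B^0_u(C,C')=\kappa_u\Re\big(P_C(u)\overline{P_{C'}(u)}\big),\qquad
B^1_u(C,C')=\kappa_u^{-1}\Re\big(P_C(\dn u)\overline{P_{C'}(\dn u)}\big).
\]
In case (H), put
\[
\kappa_u=\frac{2\,\Gamma(k+\frac12)}{\sqrt\pi\,\Gamma(k)},\qquad
B^e_u(C,C')=\kappa_u\Re\big(P_C(u)\overline{P_{C'}(u)}\big)\quad\text{for } e\equiv k \pmod 2,
\]
and let $B_u^e=0$ for the other $e\in\{0,1\}$. In both cases $B_u=B^0_u+B^1_u$.
\end{defi}

All our identities are between symmetric bilinear forms, so it suffices to prove them for $C'=C$. We fix $C$, write $P=P_C$, and allow implied constants in this section to depend on $C$ and $\Gamma$.

For $n\ge0$ let $\nu_n$ be the positive measure on $\R$ obtained by pushing forward $|P(u_n)|^2du$ under $u\mapsto\lambda_u$. For $n=0$ we include the constant function, so that $\nu_0(\{0\})=\ell(C)^2/V$.

\begin{lem}\label{lemrec}
For $n\ge1$ we have $\nu_n(\{0\})=0$ and
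\begin{equation}\label{rec}
\big(\lambda+n(n+1)\big)\,d\nu_{n+1}(\lambda)=\big(\lambda+n(n-1)\big)\,d\nu_{n-1}(\lambda).
\end{equation}
Moreover, $\int\lambda^{-1}d\nu_1=\int_Xw^2\,d\mu$.
\end{lem}

\begin{proof}
Since $P$ is invariant under the flow, $P((R+L)u_n)=0$. For $n>k$ this says
\begin{equation}\label{recu}
\big(\lambda_u+n(n+1)\big)^{1/2}P(u_{n+1})=\big(\lambda_u+n(n-1)\big)^{1/2}P(u_{n-1}),
\end{equation}
and for $n=k\ge1$ it says $P(u_{k+1})=0$. The forms with $k=n+1$ are killed by the factor on the left of \eqref{rec}, and for $n=1$ the constant function is killed by the factor on the right. This proves \eqref{rec}.

For $n\ge1$, mass at $0$ can only come from $k=1$. There $P(u_2)=0$, and $P(u_1)=\int_cf(z)\,dz=0$ because $c$ is null-homologous. By \eqref{recu}, all $P(u_n)$ vanish.

In case (M), flow invariance and Green's formula give
\begin{equation}\label{green}
iP(Ru)=P(\dn u)=\lambda_u\int_Xwu\,d\mu .
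\end{equation}
There is no boundary term, since $\partial_yu\to0$ at each cusp. Hence $|P(u_1)|^2/\lambda_u=|\int_X wu\,d\mu|^2$, and the last assertion is Parseval's identity for $w$.
\end{proof}

\subsection{A formula in finite weight}

We put
\[
\Lambda_n=\sum_\gamma\ell(C_\gamma)\,m_\gamma\big(m_\gamma+(-1)^nm_{\gamma^{-1}}\big)\ge0 .
\]
This number depends only on the parity of $n$.

\begin{lem}\label{kernels}
For fixed $n\ge0$, as $\tau\to0^+$,
\begin{equation}\label{heat}
\int e^{-\tau\lambda}d\nu_n(\lambda)=\frac{\Lambda_n}{\sqrt{4\pi\tau}}+\sum_p\frac{\cos n\theta_p}{\sin\theta_p}+o(1).
\end{equation}
For $k\ge2$, the sum $\beta_k$ of $B_u(C,C)$ over the forms of type {\rm(H)} and weight $2k$ satisfies
\begin{equation}\label{berg}
\beta_k=\frac{2k-1}{\pi}\Lambda_k+O(\sqrt k).
\end{equation}
\end{lem}

\begin{proof}
For unit vectors $v,v'$ of $\bbH$, let $d(v,v')$ be the distance between their base points, and let $\alpha(v,v')$ be the angle to $v$ from the parallel transport of $v'$ along the joining geodesic. The kernel of $e^{-\tau\Omega}$ on $\mathcal H_n$ is
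\[
\sum_{g\in\Gamma}K_\tau\big(d(v,gv')\big)e^{in\alpha(v,gv')} .
\]
As $\Omega+n^2$ is the connection Laplacian, the standard heat kernel estimates apply. For $\tau\le1$ we have $K_\tau(d)\ll_n\tau^{-1}e^{-d^2/4\tau}$, and
\[
K_\tau(d)=\frac{e^{-d^2/4\tau}}{4\pi\tau}\big(1+O_n(\tau+d^2)\big)\qquad(d\le1).
\]
The spectral expansion of the kernel converges uniformly on compact sets, so the left-hand side of \eqref{heat} is its integral over $C\times C$.

For a pair of components $C_\gamma,C_\sigma$, unfold this into integrals over one period of $S_\gamma$ times the full axes $gS_\sigma$, with $g\in\Gamma/\langle\sigma\rangle$. An axis equal to $S_\gamma$ contributes $\ell(C_\gamma)(4\pi\tau)^{-1/2}(1+O(\tau))$, with a factor $(-1)^n$ if its orientation is reversed. These terms give the first term of \eqref{heat}. The axes belonging to one crossing $p$ combine to an integral over two full geodesics, whose limit is
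\[
\frac{e^{\pm in\theta_p}}{4\pi}\int_{\R^2}e^{-(t^2+t'^2-2tt'\cos\theta_p)/4}\,dt\,dt'=\frac{e^{\pm in\theta_p}}{\sin\theta_p}.
\]
The other axes stay at a distance bounded below from the chosen period, and their total contribution tends to $0$. Taking real parts gives \eqref{heat}.

For $k\ge2$, the reproducing kernel $\sum_uu(v)\overline{u(v')}$ of $S_{2k}(\Gamma)$ has the same form, with $n=k$ and with $K_\tau(d)$ replaced by $\frac{2k-1}{4\pi}\cosh(d/2)^{-2k}$. We have
\begin{equation}\label{coshint}
\int_\R\cosh(t/2)^{-2k}\,dt=\frac{2\sqrt\pi\,\Gamma(k)}{\Gamma(k+\frac12)}=\frac4{\kappa_u},
\end{equation}
so the coinciding axes contribute $(2k-1)\Lambda_k/(\pi\kappa_u)$. Each crossing contributes $O(1)$. The other axes contribute $O(1)$ in total, by comparison with the absolutely convergent sum for $k=2$. Multiplying by $\kappa_u\ll\sqrt k$ gives \eqref{berg}.
\end{proof}

By \eqref{heat} and Karamata's theorem,
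\begin{equation}\label{weyl}
\nu_n([0,T])=\frac{\Lambda_n}{\pi}\sqrt T+o(\sqrt T).
\end{equation}
Hence the integrals $g_n=\int_{\lambda\ne0}\lambda^{-1}d\nu_n$ converge absolutely. We put
\[
G_N(C,C)=Ng_N+(N+1)g_{N+1},
\]
and define $G_N(C,C')$ by polarization.

\begin{prop}\label{finite}
For geodesic cycles $C,C'$ and every $N\ge1$,
\[
-2\pi\Lk(C,C')=\frac{\ell(C)\ell(C')}{V}+G_N(C,C')+\sum_p\rho_N(\theta_p),
\]
where $\rho_N(\theta)=2\sum_{n>N}n^{-1}\sin n\theta$ satisfies $|\rho_N(\theta)|\le4/(N\sin\theta)$.
\end{prop}

\begin{proof}
Let $C'=C$. On $\lambda\ne0$, we can rewrite \eqref{rec} as
\[
d\nu_{n-1}-d\nu_{n+1}=\frac n\lambda\big((n+1)\,d\nu_{n+1}-(n-1)\,d\nu_{n-1}\big).
\]
So $\nu_{n-1}-\nu_{n+1}$ is a finite signed measure. Since $\Lambda_{n-1}=\Lambda_{n+1}$, letting $\tau\to0$ in \eqref{heat} gives its total mass:
\begin{equation}\label{mass}
\int d(\nu_{n-1}-\nu_{n+1})=\sum_p\frac{\cos(n-1)\theta_p-\cos(n+1)\theta_p}{\sin\theta_p}=2\sum_p\sin n\theta_p .
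\end{equation}
Taking the atom of $\nu_0$ at $0$ into account, we get
\[
\delta_{n,1}\frac{\ell(C)^2}{V}+(n+1)g_{n+1}-(n-1)g_{n-1}=2\sum_p\frac{\sin n\theta_p}{n}.
\]
Sum over $1\le n\le N$. The left-hand side telescopes, and $2\sum_{n\ge1}n^{-1}\sin n\theta=\pi-\theta$. Thus
\[
\frac{\ell(C)^2}{V}+G_N(C,C)-g_1=\sum_p\big(\pi-\theta_p-\rho_N(\theta_p)\big).
\]
By Lemma~\ref{lemrec}, $g_1=\int_Xw^2d\mu$, so the formula follows from Proposition~\ref{GB}. Partial summation gives $|\rho_N(\theta)|\le2/(N\sin(\theta/2))\le4/(N\sin\theta)$.
\end{proof}

\subsection{The limit formula}

For $e\in\{0,1\}$, let $b_e$ be the push-forward of $B^e_u(C,C)\,du$ to $\R\setminus\{0\}$. For $\lambda=s(1-s)$ put
\[
Y_n(\lambda)=\frac{\Gamma(\frac{n+s}2)\,\Gamma(\frac{n+1-s}2)}{2\,\Gamma(\frac{n+1+s}2)\,\Gamma(\frac{n+2-s}2)},
\]
with the convention that $Y_n(k(1-k))=0$ for integers $k>n$.

\begin{lem}\label{weights}
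If $n\equiv e\pmod2$, then $d\nu_n=Y_n\,db_e$ on $\R\setminus\{0\}$. Moreover,
\begin{equation}\label{bweyl}
b_e((0,T])=\frac{\Lambda_e}{2\pi}T+o(T).
\end{equation}
\end{lem}

\begin{proof}
We claim that $|P(u_n)|^2=Y_n(\lambda_u)B^e_u(C,C)$ for $n\ge k$. By \eqref{recu} and
\[
\frac{Y_{n+1}(\lambda)}{Y_{n-1}(\lambda)}=\frac{(n-1+s)(n-s)}{(n+s)(n+1-s)}=\frac{\lambda+n(n-1)}{\lambda+n(n+1)},
\]
it is enough to check $n=k$ and $n=k+1$. In case (M), we have $Y_0=1/\kappa_u$ and $Y_1=\kappa_u/\lambda_u$, and $|P(u_1)|^2=|P(\dn u)|^2/\lambda_u$ by \eqref{green}. In case (H), we have $Y_k=1/\kappa_u$ and $P(u_{k+1})=0$. This proves the claim.

By Stirling's formula, $Y_e(\lambda)\sim\lambda^{-1/2}$ as $\lambda\to\infty$. So \eqref{bweyl} follows from \eqref{weyl}.
\end{proof}

We need the size of $W_N:=NY_N$. For $\Re a\ge1/2$ we have
\[
\Gamma(a)/\Gamma(a+\tfrac12)=(a-\tfrac14)^{-1/2}\big(1+O(|a|^{-2})\big).
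\]
Therefore, for $N\ge1$,
\begin{align}
W_N(\lambda)&=\Big(1+\frac\lambda{N^2}\Big)^{-1/2}\big(1+O(N^{-2})\big)&&(\lambda>0),\label{W+}\\
W_N(k(1-k))&=\Big(1-\frac{(k-\frac12)^2}{N^2}\Big)^{-1/2}\big(1+O((N+1-k)^{-2})\big)&&(2\le k\le N).\label{W-}
\end{align}
Together with \eqref{berg} and \eqref{bweyl}, these give, for $e\equiv N \pmod 2$,
\begin{equation}\label{logN}
\int W_N(\lambda)\frac{db_e(\lambda)}{|\lambda|}\ll\log2N .
\end{equation}

\begin{thm}[Theorem~\ref{main1}]\label{spectral}
Let $\Gamma$ be a cofinite Fuchsian group, and let $C,C'$ be geodesic cycles. Then the following limit exists, and
\[
-2\pi\Lk(C,C')=\frac{\ell(C)\ell(C')}{V}+\lim_{T\to\infty}\int_{0<|\lambda_u|\le T}\frac{B_u(C,C')}{\lambda_u}\,du .
\]
\end{thm}

\begin{proof}
Let $C'=C$, fix $e$, and let $N\to\infty$ with $N\equiv e\pmod2$. By Lemma~\ref{weights},
\[
Ng_N-\int_{0<|\lambda|\le N^2}\frac{db_e}{\lambda}=I_+-I_-,
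\]
where
\[
I_+=\int_0^\infty\big(W_N(\lambda)-\mathbf 1_{\lambda\le N^2}\big)\frac{db_e(\lambda)}\lambda,\qquad
I_-=\sum_{\substack{2\le k\le N\\k\equiv e\ (2)}}\big(W_N(k(1-k))-1\big)\frac{\beta_k}{k(k-1)}.
\]
We show that $I_+$ and $I_-$ have the same limit.

By \eqref{W+} and \eqref{logN},
\[
I_+=\frac1{N^2}\int_0^\infty\psi\Big(\frac{\lambda}{N^2}\Big)db_e(\lambda)+o(1),\qquad
\psi(x)=\frac{(1+x)^{-1/2}-\mathbf 1_{x\le1}}{x}.
\]
The function $\psi$ is bounded, continuous except at $x=1$, and $O(x^{-3/2})$ at infinity. By \eqref{bweyl}, the rescaled measures converge to $(\Lambda_e/2\pi)\,dx$, and they give mass $O(x)$ to $(0,x]$ uniformly in $N$. Hence
\[
I_+\to\frac{\Lambda_e}{2\pi}\int_0^\infty\psi(x)\,dx=\frac{\Lambda_e}{2\pi}\log4 .
\]

In $I_-$ we have $\beta_k/(k(k-1))=2\Lambda_e/(\pi k)+O(k^{-3/2})$ by \eqref{berg}. By \eqref{W-}, the factor $W_N-1$ is $O(k^2/N^2)$ for $k\le N/2$, and $O((N/(N+1-k))^{1/2})$ for $k>N/2$. So the ranges $k\le\epsilon N$ and $k\ge(1-\epsilon)N$ contribute $O(\sqrt\epsilon)+o(1)$. The remaining terms form a Riemann sum in $x=k/N$ with step $2/N$. Hence
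\[
I_-\to\frac{\Lambda_e}{\pi}\int_0^1\Big(\frac1{\sqrt{1-x^2}}-1\Big)\frac{dx}x=\frac{\Lambda_e}{\pi}\log2 .
\]

Thus $I_+-I_-\to0$. By \eqref{berg} and \eqref{bweyl}, the set $N^2<|\lambda|\le(N+1)^2$ has mass $o(N^2)$ for $b_0+b_1$. It follows that
\[
G_N(C,C)-\int_{0<|\lambda|\le T}\frac{d(b_0+b_1)}{\lambda}\to0\qquad\big(N=\lfloor\sqrt T\rfloor\to\infty\big).
\]
The theorem now follows from Proposition~\ref{finite}.
\end{proof}

For the modular group $V=\pi/3$, which gives Theorem~\ref{main1}.

Reversing a geodesic multiplies $P(u_n)$ by $(-1)^n$. So Example~\ref{exsym} has the following consequence.

\begin{cor}\label{inter}
For any two primitive closed geodesics on $X$, null-homologous or not,
\[
I(\gamma,\sigma)=\frac2\pi\bigg(\frac{\ell(C_\gamma)\ell(C_\sigma)}{V}+\lim_{T\to\infty}\int_{0<|\lambda_u|\le T}\frac{B^0_u(C_\gamma,C_\sigma)}{\lambda_u}\,du\bigg).
\]
For $\Gamma=\PSL_2(\Z)$, this is a formula for $-\Psi_\gamma(\sigma)$.
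\end{cor}

\begin{rem}
If $c$ and $c'$ have no unoriented geodesic in common, the polarization of $\Lambda_k$ vanishes. By \eqref{berg}, weight $2k$ then contributes $O(k^{-3/2})$ to Theorem~\ref{spectral}, and the parts (M) and (H) converge separately.
\end{rem}

\section{Central values of $L$-functions}\label{s4}

From now on $\Gamma=\PSL_2(\Z)$, and the cusp forms $u$ are Hecke eigenforms. A form $Q=[a,b,c]$ of discriminant $D$ has an axis $S_Q$, oriented from $(-b-\sqrt D)/2a$ to $(-b+\sqrt D)/2a$. The forms in a class $A\in\Cl_D^+$ define the knot $C_A$. The class number formula says that
\begin{equation}\label{cnf}
\sum_A\ell(C_A)=2\sqrt D\,L(1,\eta_D).
\end{equation}
Put $P_\chi=\sum_A\chi(A)P_{C_A}$, and define
\[
B_u(\chi)=\begin{cases}\kappa_u|P_\chi(u)|^2+\kappa_u^{-1}|P_\chi(\dn u)|^2&\text{in case (M)},\\ \kappa_u|P_\chi(u)|^2&\text{in case (H)}.\end{cases}
\]

\subsection{Eisenstein case}

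\begin{prop}\label{eis}
For $u=E(z,s)$ with $\Re s=1/2$, we have $B_u(\chi)=4\pi\sqrt D\,|L(s,\chi)|^2/|\zeta(2s)|^2$.
\end{prop}

\begin{proof}
This is Hecke's computation; compare~\cite{DIT16}. For $\Re s>1$, unfolding turns $P_\chi(u)$ and $P_\chi(\dn u)$ into sums over the forms $Q$ modulo translations. The terms are $\chi(Q)$ times
\[
\int_{S_Q}y^s\,dt=\Big(\frac{\sqrt D}{2|a|}\Big)^s\int_0^\pi\sin^{s-1}\phi\,d\phi,\qquad
\int_{S_Q}\dn y^s\,dt=\sgn(a)\,s\Big(\frac{\sqrt D}{2|a|}\Big)^s\int_0^\pi\sin^{s}\phi\,d\phi,
\]
respectively. The forms with $a>0$ correspond to primitive ideals of norm $a$, and the map $[a,b,c]\mapsto[-a,b,-c]$ multiplies the class by $J$. Hence
\[
P_\chi(u)=\frac{1+\chi(J)}2\,\frac{D^{s/2}\Gamma(\frac s2)^2}{\Gamma(s)}\frac{L(s,\chi)}{\zeta(2s)},\qquad
P_\chi(\dn u)=(1-\chi(J))\frac{D^{s/2}\Gamma(\frac{s+1}2)^2}{\Gamma(s)}\frac{L(s,\chi)}{\zeta(2s)}.
\]
These identities continue to $\Re s=1/2$. There $\kappa_u=2|\Gamma(\frac{s+1}2)/\Gamma(\frac s2)|^2$ and $|\Gamma(\frac s2)\Gamma(\frac{s+1}2)/\Gamma(s)|^2=2\pi$, which gives the result for either sign of $\chi(J)$.
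\end{proof}

\subsection{Cuspidal case}

We identify $M$ with $\PGL_2(\Z)\backslash\PGL_2(\R)$, with measure $d\mu\,d\varphi/2\pi$. Then $P_\chi$ is an adelic period over the torus $\Q(\sqrt D)^\times/\Q^\times$, up to a factor whose absolute value depends only on $D$ (see~\cite{Pop,HN}). In this setting, Waldspurger's theorem~\cite[Proposition 7]{Wal} takes the following form. There is a constant $c_D>0$, depending only on $D$, such that
\begin{equation}\label{wald}
|P_\chi(F)|^2=c_D\frac{L(\frac12,u\times\theta_\chi)}{L(1,\Ad u)}\int_\R\big\langle a_t\cdot(F+\chi(J)\,\iota\cdot F),\,F\big\rangle\,dt
\end{equation}
for every $\chi$, every cuspidal eigenform $u$, and every $\mathrm{SO}(2)$-finite vector $F$ in the representation of $\PGL_2(\R)$ generated by $u$. Here $\iota=\diag(-1,1)$, and the dot denotes right translation.

The constant is independent of $u$ and $\chi$ because the normalized local integrals at the finite primes are. For $p\nmid D$ this is Waldspurger's unramified computation. For $p\mid D$, the local torus is the union of two cosets of its unit subgroup. Let $h_u(p)$ be the normalized Hecke eigenvalue and $\mathfrak p$ the prime above $p$. The local integral is then a fixed volume times
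\[
1+\chi(\mathfrak p)\frac{h_u(p)\sqrt p}{p+1}=\zeta_p(2)\frac{L_p(\frac12,u\times\theta_\chi)}{L_p(1,\Ad u)} .
\]

\begin{prop}\label{cusp}
For every cuspidal Hecke eigenform $u$ of type {\rm(M)} or {\rm(H)},
\[
B_u(\chi)=2\pi\sqrt D\,\frac{L(\frac12,u\times\theta_\chi)}{L(1,\Ad u)} .
\]
\end{prop}

\begin{proof}
Let $\mathcal R$ be the ratio of $L$-values. We first show that $B_u(\chi)=4c_D\mathcal R$.

In case (H), the vector $\iota\cdot u$ lies in the antiholomorphic discrete series, so it does not contribute to \eqref{wald}. Also $\langle a_t\cdot u,u\rangle=\cosh(t/2)^{-2k}$. The claim follows from \eqref{coshint}.

In case (M), we have $\langle a_t\cdot u,u\rangle=\Phi(\cosh t)$ with the spherical function
\[
\Phi(\xi)={}_2F_1\big(\tfrac s2,\tfrac{1-s}2;1;1-\xi^2\big).
\]
Two points at signed distances $r,r'$ from a geodesic, whose projections to it are $t$ apart, have distance $d$ with $\cosh d=\cosh r\cosh r'\cosh t-\sinh r\sinh r'$. Differentiating in $r$ and $r'$ at $0$ gives $\langle a_t\cdot\dn u,\dn u\rangle=-\Phi'(\cosh t)$. Put $x=\sinh^2t$. By Euler's transformation and by differentiation,
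\begin{align*}
\Phi(\cosh t)&=\cosh t\cdot{}_2F_1\big(1-\tfrac s2,\tfrac{1+s}2;1;-x\big),\\
-\Phi'(\cosh t)&=\tfrac12\lambda_u\cosh t\cdot{}_2F_1\big(1+\tfrac s2,\tfrac{3-s}2;2;-x\big).
\end{align*}
The Mellin transform
\[
\int_0^\infty{}_2F_1(a,b;c;-x)\frac{dx}{\sqrt x}=\frac{\sqrt\pi\,\Gamma(a-\frac12)\Gamma(b-\frac12)\Gamma(c)}{\Gamma(a)\Gamma(b)\Gamma(c-\frac12)}
\]
now gives
\[
\int_\R\langle a_t\cdot u,u\rangle\,dt=\frac2{\kappa_u},\qquad\int_\R\langle a_t\cdot\dn u,\dn u\rangle\,dt=2\kappa_u .
\]
The vectors $u$ and $\dn u$ are eigenvectors of $\iota$ with opposite signs. So $F+\chi(J)\,\iota\cdot F$ equals $2F$ for one of them and $0$ for the other. In either case $B_u(\chi)=4c_D\mathcal R$.

It remains to find $c_D$. Take $\chi=1$. By \eqref{berg}, there is a holomorphic eigenform with $k$ even and $B_u(1)\ne0$. Let $f=q+\cdots$ be its Hecke normalization. The explicit period formula of Kohnen--Zagier~\cite{KZ} and Popa~\cite[Theorem 6.3.1]{Pop}, and the Rankin--Selberg formula, state that
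\[
\Big|\sum_{[Q]}\int_{\Gamma_Q\backslash S_Q}f(z)Q(z,1)^{k-1}dz\Big|^2=\frac{D^{k-1/2}\Gamma(k)^2}{(2\pi)^{2k}}L(\tfrac12,u\times\theta_1),\qquad
\|f\|^2=\frac{2\,\Gamma(2k)}{\pi(4\pi)^{2k}}L(1,\Ad u).
\]
On $S_Q$ we have $dz/dt=ye^{i\varphi}=-Q(z,1)/\sqrt D$. Therefore
\[
B_u(1)=\sqrt D\,\frac{2^{2k}\sqrt\pi\,\Gamma(k)\Gamma(k+\frac12)}{\Gamma(2k)}\,\mathcal R=2\pi\sqrt D\,\mathcal R,
\]
and so $4c_D=2\pi\sqrt D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Write $\sum_A\chi(A)C_A=C_1+iC_2$ with real cycles $C_1,C_2$. By symmetry of $\Lk$, the double sum in the theorem is $\Lk(C_1,C_1)+\Lk(C_2,C_2)$. Also
\[
B_u(C_1,C_1)+B_u(C_2,C_2)=\tfrac12\big(B_u(\chi)+B_u(\bar\chi)\big),
\]
and $\chi$ and $\bar\chi$ have the same $L$-functions. Apply Theorem~\ref{spectral} to $C_1$ and $C_2$, and insert \eqref{cnf} and Propositions~\ref{eis} and~\ref{cusp}. The Eisenstein integral converges absolutely, by the mean square bound $\int_{-T}^T|L(\frac12+ir,\chi)|^2dr\ll T^{1+\epsilon}$ and the standard lower bound for $|\zeta(1+2ir)|$. So it may be taken out of the limit.
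\end{proof}

\begin{ex}
For $D=5$ there is one class, represented by $\gamma=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. It is conjugate to its inverse, so $w=0$. There are four crossings, all above $z=i$, two with $\cos\theta=3/5$ and two with $\cos\theta=-3/5$. Proposition~\ref{GB} gives $\Lk(C_\gamma,C_\gamma)=-1$, in agreement with the value $\Psi_\gamma(\gamma)=-4$ found in~\cite{Mat24}. Hence the cuspidal and Eisenstein terms of Theorem~\ref{main2} add up to
\[
1-\frac{24}{\pi^2}\log^2\frac{1+\sqrt5}2 .
\]
\end{ex}

\section{Applications}\label{s5}

\subsection{Large discriminants}

Let $H\subset\Cl_D^+$ be a coset of a subgroup. The measures $\nu_n$ and $b_e$ now refer to $C_H$, and implied constants are independent of $D$ and $H$.

The subconvexity theorem of Michel--Venkatesh~\cite[Theorems 1.1 and 1.2]{MV} gives an absolute $\delta_0>0$ such that
\[
L(\tfrac12,u\times\theta_\chi)\ll|\lambda_u|^{O(1)}D^{1/2-\delta_0},\qquad|L(\tfrac12+ir,\chi)|^2\ll(1+|r|)^{O(1)}D^{1/2-\delta_0}.
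\]
We also have $L(1,\Ad u)^{-1}\ll|\lambda_u|^\epsilon$ by~\cite{HL}, and $\zeta(1+2ir)^{-1}\ll(1+|r|)^\epsilon$. By orthogonality of characters, $P_{C_H}$ is an average of functionals $P_\chi$ with coefficients of modulus one. So $B_u(C_H,C_H)\le\max_\chi B_u(\chi)$. Propositions~\ref{eis} and~\ref{cusp} and Weyl's law give an absolute $a>0$ with
\begin{equation}\label{subc}
(b_0+b_1)([-N^2,N^2])\ll N^aD^{1-\delta_0}\qquad(N\ge1).
\end{equation}
This is useful only for small eigenvalues. We control the large ones through the crossing angles.

\begin{lem}\label{tail}
There is an absolute $\delta_1>0$ such that $\int_{\lambda\ne0}|\lambda|^{-1}d\nu_n\ll n^aD^{1-\delta_1}$ for all $n\ge1$.
\end{lem}

\begin{proof}
Since $\lambda_u\ge1/4$ in case (M), the factors $Y_n(\lambda_u)$ are bounded uniformly in $n$ and $u$. So Lemma~\ref{weights} and \eqref{subc} give
\begin{equation}\label{low}
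\nu_n\big(\{0<|\lambda|\le N^2\}\big)\ll N^aD^{1-\delta_0}\qquad(n\ge0).
\end{equation}
Let $e\in\{0,1\}$, and let $N\ge2$ satisfy $N\equiv e\pmod2$. Sum \eqref{mass} over $n=e+1,e+3,\dots,N-1$. Using Lemma~\ref{count} and \eqref{low}, we get
\[
\int_{\lambda>0}d(\nu_e-\nu_N)\le\sum_p\frac2{\sin\theta_p}+\nu_N((-\infty,0))\ll D^{1+\epsilon}+N^aD^{1-\delta_0}.
\]
On $\lambda>0$, the recurrence \eqref{rec} gives
\[
d(\nu_e-\nu_N)=\bigg(1-\prod_n\Big(1-\frac{2n}{\lambda+n(n+1)}\Big)\bigg)d\nu_e,
\]
with the product over the same $n$. The factor in front of $d\nu_e$ is non-negative, and it is $\gg N^2/\lambda$ for $\lambda\ge N^2$. Treating $\lambda<N^2$ by \eqref{low}, we obtain
\[
\int_{\lambda>0}\frac{d\nu_e}\lambda\ll\frac{D^{1+\epsilon}}{N^2}+N^aD^{1-\delta_0}.
\]
With $N\asymp D^{\delta_0/(a+2)}$, this is $O(D^{1-\delta_1})$ for $\delta_1=\delta_0/(a+2)$.

For general $n\equiv e\pmod 2$, we have $\nu_n\le\nu_e$ on $\lambda>0$ by \eqref{rec}. The negative part of $\nu_n$ lies in $[-n^2,-2]$ and is bounded by \eqref{low}.
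\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
By the Cauchy--Schwarz inequality and Lemma~\ref{tail},
\[
G_N(C_H,C_{H'})\ll N^{a+1}(DD')^{(1-\delta_1)/2}.
\]
By Lemma~\ref{count}, $\sum_p|\rho_N(\theta_p)|\ll(DD')^{1/2+\epsilon}/N$. Take $N\asymp(DD')^{\delta_1/(2a+4)}$ in Proposition~\ref{finite}. The theorem follows for any $\delta<\delta_1/(2a+4)$.
\end{proof}

\subsection{Hecke translates}

The correspondence $T_m$ sends $\Gamma v\in M$ to $\sum_g\Gamma gv$, where $g$ runs over the $\sigma_1(m)$ classes of integral matrices of determinant $m$. It commutes with the flow. So $T_mC_\gamma$ is a geodesic cycle with non-negative integer coefficients and length $\sigma_1(m)\ell(C_\gamma)$. In terms of the normalized Hecke eigenvalues $h_u(m)\in\R$,
\[
P_{T_mC_\gamma}(u_n)=\sqrt m\,h_u(m)P_{C_\gamma}(u_n).
\]
Let $d(m)$ be the number of divisors of $m$. The bound $|h_u(m)|\le d(m)$ holds trivially for Eisenstein series, and by Deligne's theorem~\cite{Del} for holomorphic forms.

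\begin{thm}[Theorem~\ref{main4}]\label{hecke}
For every $\gamma$ we have $\mathcal E_\gamma(m)\ge-O_\gamma(m\,d(m)^2\log2m)$. For each $\vartheta\ge0$, the following are equivalent.
\begin{enumerate}
\item $|h_u(m)|\le d(m)m^\vartheta$ for all $m$ and all Hecke--Maass cusp forms $u$ of level one.
\item $\mathcal E_\gamma(m)\le O_{\gamma,\epsilon}(m^{1+2\vartheta+\epsilon})$ for all primitive hyperbolic $\gamma$ and all $\epsilon>0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $D_\gamma=\operatorname{tr}(\gamma)^2-4$. The components of $T_mC_\gamma$ come from integral forms of discriminant $m^2D_\gamma$, and their coefficients are $O_\gamma(\sigma_1(m))$. By Lemma~\ref{count}, the crossings of $T_mC_\gamma$ with itself satisfy $\sum_p1/\sin\theta_p\ll_\gamma m^6$. Take $N=m^6$ in Proposition~\ref{finite}. By the proof of Lemma~\ref{weights},
\[
2\pi\mathcal E_\gamma(m)=m\sum_{n=N}^{N+1}\int h_u(m)^2\,W_n(\lambda_u)\frac{B_u^{\,n\bmod2}(C_\gamma,C_\gamma)}{\lambda_u}\,du+O_\gamma(1).
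\]
By Deligne's bound and \eqref{logN}, the terms of type (H) contribute $O_\gamma(m\,d(m)^2\log2m)$. The terms of type (M) are all non-negative. This proves the lower bound, and \eqref{logN} also shows that (1) implies (2).

Now assume (2), and fix a Maass cusp form $u$. By Lemma~\ref{nonvan}, there is $\gamma$ with $B_u(C_\gamma,C_\gamma)>0$. Drop all other terms of type (M). Since $W_n(\lambda_u)\to1$, we get $h_u(m)\ll_{u,\epsilon}m^{\vartheta+\epsilon}$. Letting $m$ run over the powers of a prime $p$ shows that both Satake parameters at $p$ have modulus at most $p^\vartheta$. This gives (1).
\end{proof}

\appendix

\section{Pairs of quadratic forms}\label{appA}

\begin{lem}\label{count}
Let $D,D'>0$ be non-square discriminants, and let $f^2$ be the largest square dividing $D$. Consider the $\PSL_2(\Z)$-classes of pairs $(Q,Q')$ of integral forms of discriminants $D,D'$ whose axes cross, say at the angle $\theta$. Summing over these classes,
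\[
\sum\frac1{\sin\theta}\ll_\epsilon f\,(DD')^{1/2+\epsilon}.
\]
\end{lem}

These classes are exactly the crossings of the corresponding closed orbits. For fundamental $D$ we have $f\le2$.

\begin{proof}
Write $\operatorname{disc}(xQ+yQ')=Dx^2+2nxy+D'y^2$ with $n\in\Z$, and put $Z=\sqrt{DD'}$. The axes cross exactly when $|n|<Z$, and then $|\cos\theta|=|n|/Z$. A pair with given $n$ is an embedding of this non-degenerate binary form in the ternary lattice $(\Z^3,\operatorname{disc})$.

By~\cite[Proposition 3.4]{ELMV}, the number of such embeddings modulo $\mathrm{SO}_{\operatorname{disc}}(\Z)$ is $\ll_\epsilon f_0\max(D,D',|n|)^\epsilon$, where $f_0^2$ is the largest square dividing $\gcd(D,2n,D')$. The group $\PSL_2(\Z)$ has finite index in $\mathrm{SO}_{\operatorname{disc}}(\Z)$, and $f_0\le f$.

It remains to see that $\sum_{|n|<Z}(1-n^2/Z^2)^{-1/2}\ll Z$. The two extreme terms are at most $Z$, because $Z^2-n^2\ge1$. The others are bounded by comparison with the integral.
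\end{proof}

\section{Non-vanishing of periods}\label{appB}

\begin{lem}\label{nonvan}
For every Hecke--Maass cusp form $u$ on $\PSL_2(\Z)$, there is a modular knot $C$ with $B_u(C,C)>0$.
\end{lem}

\begin{proof}
Suppose that $u$ and $\dn u$ have vanishing periods along all closed geodesics. Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\PSL_2(\Z)$ with $c>0$, and put $\gamma_j=\left(\begin{smallmatrix}1&j\\0&1\end{smallmatrix}\right)g$. As $j\to\infty$, the repelling and attracting fixed points of $\gamma_j$ tend to $-d/c$ and $\infty$.

Let $z_j$ be the highest point of the axis. Along the arc from $\gamma_j^{-1}z_j$ to $z_j$, the height $\Im z$ increases and $\Im gz=\Im\gamma_jz$ decreases. As $u$ is a cusp form, the two end portions where $\Im z>Y$ or $\Im gz>Y$ contribute $O(e^{-Y})$ to either period, uniformly in $j$. The rest of the arc converges to a segment of the line $\Re z=-d/c$. Hence
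\[
\int_0^\infty u(x+iy)\frac{dy}y=\int_0^\infty\partial_xu(x+iy)\,dy=0\qquad\text{for all }x\in\Q .
\]
Sum these over $x=j/c$ against $\bar\psi(j)$, where $\psi$ is a primitive character modulo $c$. According to the parities of $u$ and $\psi$, one of the two sums is a non-zero multiple of $L(\frac12,u\otimes\psi)$. So all these central values vanish. This contradicts Rohrlich's theorem~\cite{Roh} that $L(\frac12,u\otimes\psi)\ne0$ for infinitely many primitive $\psi$.
\end{proof}

\end{document}
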